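\documentclass{article}
\usepackage{fullpage,amsfonts,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\sech}{sech}
\newcommand{\U}{\mathcal U}
\newcommand{\const}{\mathrm{const}}
\title{Separatrix splitting and non-integrability of the double pendulum\\ for all values of the parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the planar double pendulum with arbitrary lengths and mass distributions.
At high energy it is close to the weightless pendulum, which is integrable and has a hyperbolic periodic orbit with two separatrix loops.
The splitting of these loops is described by two constants, which are exponentially small when the frequency of the orbit is large compared to its Lyapunov exponent.
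We prove that they never vanish together.
Consequently, every double pendulum with non-zero coupling and non-zero gravity has transversal homoclinic orbits on all sufficiently high energy levels, and it has no second analytic or meromorphic integral.
There are no exceptional parameter values, and the proof uses no numerical computation.
We also express the exponentially small asymptotics in terms of positive Stokes constants.
\end{abstract}

\section{Setting of the problem}

Splitting of separatrices is the usual way to prove that a Hamiltonian system is chaotic.
For a family of systems it is often possible to compute the splitting in a limit case and to conclude, by analyticity, that it is non-zero for generic parameters.
Such an argument says nothing about any prescribed member of the family.
To find all integrable members one has to exclude every zero of the splitting, and this is difficult where the splitting is exponentially small.

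In this paper we do this for the planar double pendulum. Its Lagrangian is $T+\Re G$, where
\begin{equation}\label{Eq:L}
T=\tfrac12A_1\dot\theta_1^2+B\cos(\theta_2-\theta_1)\,\dot\theta_1\dot\theta_2+\tfrac12A_2\dot\theta_2^2,
\qquad
G=g_1e^{i\theta_1}+g_2e^{i\theta_2}.
\end{equation}
We assume only that $A_1,A_2>0$, $A_1A_2>B^2$ and $g_1,g_2\in\mathbb C$.
The classical pendulum with point masses $m_1,m_2$ and rods of lengths $l_1,l_2$ has
$$
A_1=(m_1+m_2)l_1^2,\quad A_2=m_2l_2^2,\quad B=m_2l_1l_2,\quad g_1=(m_1+m_2)gl_1,\quad g_2=m_2gl_2 .
$$
The form (\ref{Eq:L}) also covers two arbitrary rigid bodies. A non-real $g_1$ appears when the centre of mass of the first body is off the line through the two hinges.

The energy $E=T-\Re G$ is conserved. A second integral is evident in two cases: for $B=0$ the links move independently, and for $g_1=g_2=0$ the angular momentum is conserved. We will show that there are no other cases.

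Let $B\ne0$. Shifting $\theta_2$ by $\pi$ if necessary, dividing the Lagrangian by $|B|$ and renumbering the angles, we may assume that
$$
B=1,\qquad A_1\ge A_2 .
$$
Put $\varphi=\theta_2-\theta_1$ and $\vartheta=\theta_1+\varphi/2$. The angular momentum $J$ and the kinetic energy are given by
\begin{equation}\label{Eq:JT}
J=M\dot\vartheta-\frac{A_1-A_2}{2}\,\dot\varphi,
\qquad
2T=\frac{J^2+\Delta\dot\varphi^2}{M},
\end{equation}
where
$$
M=A_1+A_2+2\cos\varphi,\qquad \Delta=A_1A_2-\cos^2\varphi .
$$
We write $M_0=A_1+A_2-2>0$ and $M_1=A_1+A_2+2$ for the extreme values of $M$.

After a rescaling of time, the motion with energy $E>0$ becomes the motion with the Lagrangian $T+\varepsilon\Re G$ on the level
\begin{equation}\label{Eq:level}
T-\varepsilon\Re G=\tfrac12,\qquad \varepsilon=\frac1{2E}.
\end{equation}
For $\varepsilon=0$ the momentum $J$ is constant, and the effective potential $J^2/2M$ has a non-degenerate maximum at $\varphi=\pi$.
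So the level (\ref{Eq:level}) contains a hyperbolic periodic orbit $\Gamma_0$ with $\varphi=\pi$ and $J=\sqrt{M_0}$. It describes a uniform rotation of the folded pendulum.
Its stable and unstable manifolds coincide and form two loops
\begin{equation}\label{Eq:loops}
J=\sqrt{M_0},\qquad \sqrt{\Delta}\,\dot\varphi=\pm2\cos\frac\varphi2,\qquad |\varphi|<\pi .
\end{equation}
The frequency of $\Gamma_0$ is $\omega=M_0^{-1/2}$ and its Lyapunov exponent is $\lambda=(A_1A_2-1)^{-1/2}$. The decisive parameter is their ratio
$$
\nu=\frac\omega\lambda=\sqrt{\frac{A_1A_2-1}{M_0}} .
$$
For point masses $\nu^2=m_1l_1l_2/\bigl(m_1l_1^2+m_2(l_1-l_2)^2\bigr)$, so $\nu$ takes all positive values already in the classical case.
Our main theorem says that gravity always splits at least one of the loops (\ref{Eq:loops}).

Chaotic motion of the double pendulum is well documented by experiments and simulations \cite{SGWY,KBKB}.
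The proofs known to us all restrict the parameters.
Burov \cite{Burov} and Dullin \cite{Dullin} applied the Poincar\'e--Melnikov method to compound pendula close to integrable ones.
Bolotin and Negrini \cite{BN} used a variational criterion, which works near the maximum of the potential energy when the parameters satisfy an inequality.
Ivanov \cite{Ivanov} studied the classical pendulum near limit values of its parameters, including a regime of exponentially small splitting.
The closest result is due to Moauro and Negrini \cite{MN}. They proved chaos at high energy, which is also our regime, under a restriction on the ratio of the masses.

Differential Galois theory has been applied to several modifications of the system \cite{SS,SM}.
It needs an explicit particular solution, which is the obstacle in the case of the double pendulum itself.
To our knowledge, non-integrability for all parameters has remained open, even for point masses and even in the class of complex meromorphic integrals.

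\section{Angular momentum as a measure of the splitting}

Consider the sections $\Sigma_\pm=\{\varphi=0,\ \pm\dot\varphi>0\}$ of the level (\ref{Eq:level}), with coordinates $(\vartheta,J)$.
Each loop (\ref{Eq:loops}) crosses the corresponding section along the circle $J=\sqrt{M_0}$.
For small $\varepsilon$ the orbit $\Gamma_0$ continues to a hyperbolic periodic orbit $\Gamma_\varepsilon$.
The first intersections of its stable and unstable manifolds with $\Sigma_\pm$ are graphs
$$
J=J^s_\pm(\vartheta,\varepsilon)\qquad\mbox{and}\qquad J=J^u_\pm(\vartheta,\varepsilon)
$$
of functions which are smooth in both variables.

\begin{theorem}[Main theorem]\label{Th:main}
Let $B\ne0$ and $(g_1,g_2)\ne(0,0)$. There are complex constants $\Theta_+$ and $\Theta_-$, not both zero, such that
\begin{equation}\label{Eq:split}
J^s_\pm-J^u_\pm=\varepsilon\,\Im\bigl(\Theta_\pm e^{i\vartheta}\bigr)+O(\varepsilon^2)
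\end{equation}
in the $C^1$ norm with respect to $\vartheta$.
Consequently, there is $E_0$ such that every energy level with $E>E_0$ contains a hyperbolic periodic orbit with a transversal homoclinic orbit.
\end{theorem}

We call a function on a real-analytic manifold meromorphic if it is locally a quotient of two complex-valued real-analytic functions. This includes real-analytic functions and restrictions of complex meromorphic ones.

\begin{corollary}\label{Co:main}
Under the same assumptions, the flow on every level with $E>E_0$ has positive topological entropy, and all its meromorphic integrals are constant.
The double pendulum has a meromorphic integral functionally independent of the energy if and only if $B=0$ or $g_1=g_2=0$.
\end{corollary}

The expansion (\ref{Eq:split}) is the classical formula of Poincar\'e and Melnikov \cite{Melnikov}. The content of the theorem is that $\Theta_+$ and $\Theta_-$ have no common zero.
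We know no closed formula for these constants. They are oscillatory integrals with a hyperelliptic phase, and for large $\nu$ they are exponentially small.

We approach them with the idea used by Gelfreich and Lerman \cite{GL} for the $0^2i\omega$ bifurcation, which goes back to Lazutkin (see \cite{GL01}).
One expands the separatrix in powers of $1/\cosh^2$ and re-expands the result near the complex pole of this function.
There all orders become comparable, and together they produce a Stokes constant, which multiplies the exponentially small factor.
In \cite{GL} it is argued from analyticity that this constant is generically non-zero. In general one cannot expect more, see \cite{BGLP} for a study of zeros of a Stokes constant.

For the double pendulum we find a parametrisation of the separatrix in which all orders contribute with the same sign.
In Section~\ref{Se:stokes} this gives positive Stokes constants, which describe the limit $\nu\to\infty$.
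Sign arguments for Stokes constants of maps were used earlier in \cite{Suris,GS}.
In Section~\ref{Se:fast} we turn the sign property of the same expansion into exact inequalities, valid for all $\nu^2\ge2$.
For $\nu^2\le2$ the oscillation is slow, and estimates on the real axis suffice (Section~\ref{Se:slow}).

\section{Splitting constants and the unperturbed separatrix}

\subsection{The first order of the splitting}

\begin{lemma}\label{Le:melnikov}
Equation (\ref{Eq:split}) holds with
\begin{equation}\label{Eq:Theta}
\Theta_\pm=\int_{-\infty}^{\infty}\bigl(G+i\omega^{-1}\dot G\bigr)\,dt ,
\end{equation}
where the integral is taken along the solution of (\ref{Eq:loops}) with $\varphi(0)=\vartheta(0)=0$.
\end{lemma}

\begin{proof}
The equations of motion give $\dot J=-\varepsilon\Im G$. So the function $K=J-\varepsilon\omega^{-1}\Re G$ satisfies $\dot K=-\varepsilon\Im R$, where
$$
R=G+i\omega^{-1}\dot G=\sum_{j=1,2}g_j\bigl(1-\dot\theta_j/\omega\bigr)e^{i\theta_j}.
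$$
The function $R$ vanishes on $\Gamma_0$. Hence $K=K_\varepsilon+O(\varepsilon^2)$ on $\Gamma_\varepsilon$, where $K_\varepsilon$ is a constant.

Consider the stable trajectory which starts on $\Sigma_\pm$ with a given $\vartheta$.
Its distance from $\Gamma_\varepsilon$ is $O(e^{-\lambda t/2})$ uniformly in small $\varepsilon$, so $R=O(e^{-\lambda t/2}+\varepsilon)$ along it.
On bounded time intervals it converges to the unperturbed trajectory.
Integrating $\dot K$ up to $t=4\lambda^{-1}|\log\varepsilon|$, we find that the initial value of $K$ is
$$
K_\varepsilon+\varepsilon\int_0^\infty\Im R\,dt+o(\varepsilon),
$$
with the integral taken along the unperturbed trajectory.
For the unstable trajectory the same formula holds with $-\int_{-\infty}^0$ in place of $\int_0^\infty$.

The two initial points have the same angles, so the difference of the values of $K$ equals $J^s_\pm-J^u_\pm$.
A rotation of the trajectory by $\vartheta$ multiplies $R$ by $e^{i\vartheta}$.
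This identifies the derivative of $J^s_\pm-J^u_\pm$ with respect to $\varepsilon$ at zero. The bound for the remainder follows from smoothness.
\end{proof}

\subsection{Parametrisation of the separatrix}

On the loop with $\dot\varphi>0$ we introduce a variable $r\in\mathbb R$ by
$$
\tan\frac\varphi2=\sqrt{M_1/M_0}\,\sinh r .
$$
We also define $\gamma\in(-\frac\pi2,\frac\pi2)$, $y$ and $z$ by
$$
\sin\gamma=\tanh r,\qquad y=\cos\gamma=\frac1{\cosh r},\qquad z=y^2 ,
$$
so that $d\gamma=y\,dr$. Let
$$
\kappa=\frac4{M_1},\qquad \beta=\frac{A_1-A_2}{\sqrt{M_0M_1}} .
$$
Since $M_0M_1=(A_1-A_2)^2+4(A_1A_2-1)$, we have
\begin{equation}\label{Eq:param}
0<\kappa<1,\qquad 0\le\beta<1,\qquad \kappa\nu^2=1-\beta^2 .
\end{equation}
From $M=M_0+4\cos^2\frac\varphi2$ we obtain
\begin{equation}\label{Eq:M}
M=\frac{M_0}{1-\kappa z},\qquad
\cos\frac\varphi2=\sqrt{\frac M{M_1}}\cos\gamma,\qquad
\sin\frac\varphi2=\sqrt{\frac M{M_0}}\sin\gamma,\qquad
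d\varphi=\frac{2M\,d\gamma}{\sqrt{M_0M_1}} .
\end{equation}

We define the phase $\psi$ by $\dot\psi=\sqrt{M_0}/M$ and $\psi(0)=0$.
Then (\ref{Eq:JT}) and (\ref{Eq:M}) give $\vartheta=\psi+\beta\gamma$.
The second loop is obtained by changing the signs of $\varphi$ and $\gamma$ and keeping $\psi$.
Equation (\ref{Eq:loops}) gives $dt=\sqrt{\Delta M/M_0}\,dr$. Writing $\Delta=\nu^2M_0+\sin^2\varphi$, we arrive at
\begin{equation}\label{Eq:psi}
\left(\frac{d\psi}{dr}\right)^2=\frac\Delta M=\nu^2(1-\kappa z)+\kappa z\,\frac{1-z}{1-\kappa z} .
\end{equation}
Thus $r\mapsto\psi$ is an odd diffeomorphism of $\mathbb R$, and
\begin{equation}\label{Eq:lip}
0<\frac{d\psi}{dr}\le\max\{\nu,1\}.
\end{equation}

\subsection{Reduction to four real integrals}

Below we integrate $e^{i\psi}$ against functions which converge exponentially as $\psi\to\pm\infty$.
Such integrals are understood in the sense of Abel: we insert $e^{-\delta|\psi|}$ and let $\delta\to+0$.
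Integration by parts then produces no terms at infinity. In particular, the term with $\dot G$ in (\ref{Eq:Theta}) contributes nothing.

By (\ref{Eq:M}), on the two loops
$$
G=\sqrt M\,e^{i\psi}\left(k_0e^{\mp i(1-\beta)\gamma}+k_1y\,e^{\pm i\beta\gamma}\right),
\qquad
k_0=\frac{g_1-g_2}{\sqrt{M_0}},\quad k_1=\frac{g_1+g_2}{\sqrt{M_1}}-k_0 .
$$
Put
$$
\rho=(1-\kappa z)^{-3/2},\qquad \mu_0=1-\beta,\qquad \mu_1=\beta ,
$$
and for $j=0,1$ define
\begin{equation}\label{Eq:CS}
C_j=\int_0^\infty\rho\,y^j\cos(\mu_j\gamma)\cos\psi\,d\psi,
\qquad
S_j=\int_0^\infty\rho\,y^j\sin(\mu_j\gamma)\sin\psi\,d\psi .
\end{equation}
Since $\sqrt M\,dt=M_0\,\rho\,d\psi$, we get
\begin{equation}\label{Eq:ThetaCS}
\Theta_\pm=2M_0\bigl(k_0(C_0\pm S_0)+k_1(C_1\mp S_1)\bigr).
\end{equation}
The linear map $(g_1,g_2)\mapsto(\Theta_+,\Theta_-)$ is therefore invertible if and only if
$$
\mathcal D=C_0S_1+C_1S_0
$$
is not zero. The number $\mathcal D$ depends only on $\nu$ and $\beta$. It is positive by the following statement, which is proved in Sections~\ref{Se:fast} and~\ref{Se:slow}.

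\begin{proposition}\label{Pr:signs}
For all values of the parameters, $C_0>0$, $C_1>0$, $S_0>0$ and $S_1\ge0$.
\end{proposition}

\section{Expansions and Stokes constants}\label{Se:stokes}

\subsection{Expansion in powers of $1/\cosh^2r$}

We rewrite (\ref{Eq:psi}) as
\begin{equation}\label{Eq:P}
\frac{d\psi}{dr}=\nu\sqrt{1-P(z)},\qquad P(z)=a_1z+\frac{a_2z^2}{1-\kappa z},
\end{equation}
where
$$
a_1=\kappa(1-\nu^{-2}),\qquad a_2=\kappa(1-\kappa)\nu^{-2}.
$$
For $\nu\ge1$ the Taylor coefficients of $P$ are non-negative.
Since $P(1)<1$, the Taylor series of $(1-P)^{-1}$ and $(1-P)^{-1/2}$ also have non-negative coefficients, and their radii of convergence exceed one.

\begin{lemma}\label{Le:coef}
If $\nu^2\ge2$, then
$$
\frac{1-z}{1-P(z)}=1-\sum_{n\ge1}e_nz^n,\qquad\mbox{where } e_1\ge\tfrac12\mbox{ and all } e_n\ge0 .
$$
\end{lemma}

\begin{proof}
By (\ref{Eq:param}), the number $\sigma=a_2-\kappa a_1$ equals $\kappa\beta^2\nu^{-2}$, so $\sigma\ge0$. We have
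$$
\frac1{1-P(z)}=\frac{1-\kappa z}{1-(a_1+\kappa)z-\sigma z^2}=\sum_{n\ge0}d_nz^n,
$$
where $d_0=1$, $d_1=a_1$ and $d_{n+1}=(a_1+\kappa)d_n+\sigma d_{n-1}$ for $n\ge1$. In particular, $d_2=a_1^2+a_2$.
The differences $e_n=d_{n-1}-d_n$ satisfy the same recurrence for $n\ge2$, so it is enough to check the first two of them.
Since $0\le a_1\le\kappa\le\nu^{-2}\le\frac12$, we get $e_1=1-a_1\ge\frac12$ and
$$
e_2=a_1(1-a_1)-a_2\ge\kappa(1-\kappa)(1-2\nu^{-2})\ge0 .
$$
This proves the lemma.
\end{proof}

\subsection{Re-expansion near the pole $r=i\pi/2$}

We first show what the signs of the coefficients mean in the limit $\nu\to\infty$.
This explains the argument of Section~\ref{Se:fast}, which does not use the asymptotic formula itself.

Introduce the inner variable $\tau$ by $r=i\pi/2-i\tau/\nu$. Then
\begin{equation}\label{Eq:inner}
y=\frac1{\sin(\tau/\nu)},\qquad \tanh r=i\cot\frac\tau\nu,\qquad e^{-i\gamma}=\cot\frac\tau{2\nu}.
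\end{equation}
Put $\alpha=1-\beta^2$. For fixed $\tau$ and $\nu\to\infty$ we have $\kappa z\to\alpha\tau^{-2}$ and
$$
P\to P_0(\tau)=\frac\alpha{\tau^2}+\frac\alpha{\tau^2(\tau^2-\alpha)} .
$$
For $p>0$ define coefficients $c_n(p)$ by
\begin{equation}\label{Eq:cn}
-\frac d{d\tau}\Bigl(\tau^{-p}(1-\alpha\tau^{-2})^{-3/2}\Bigr)\,
\exp\int_\tau^\infty\Bigl(1-\sqrt{1-P_0(s)}\Bigr)ds
=\sum_{n\ge0}c_n(p)\,\tau^{-p-1-n}.
\end{equation}
The series converges absolutely for $|\tau|\ge4$.
The function $1-\sqrt{1-x}$ has non-negative Taylor coefficients, so all $c_n(p)\ge0$. Also $c_0(p)=p$.
We define the Stokes constants
$$
b_p=\sum_{n\ge0}\frac{c_n(p)}{\Gamma(p+1+n)}\ \ge\ \frac1{\Gamma(p)}\ >\ 0 .
$$

\begin{theorem}\label{Th:asymp}
As $\nu\to\infty$, uniformly for $\beta$ in compact subsets of $[0,1)$,
$$
\mathcal D=\pi^2\nu^2e^{-\pi\nu}\bigl(b_{1-\beta}\,b_{1+\beta}+o(1)\bigr).
$$
\end{theorem}

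\begin{proof}
For $j\in\{0,1\}$ and $|\mu|\le1$ let $F=\rho\,y^je^{-i\mu\gamma}$, $p=j+\mu$ and
$$
I_{j,\mu}=\int_{-\infty}^\infty Fe^{i\psi}d\psi=i\int_{-\infty}^\infty\frac{dF}{dr}\,e^{i\psi}dr .
$$
Then $I_{j,\pm\mu_j}=2(C_j\pm S_j)$, and hence
\begin{equation}\label{Eq:DI}
8\mathcal D=I_{0,1-\beta}\,I_{1,\beta}-I_{0,\beta-1}\,I_{1,-\beta}.
\end{equation}

In the strip $4\le\Re\tau\le\pi\nu/2$ we have $|y|\le\pi\nu/(2|\tau|)$. It follows that $|\kappa z|<\frac16$ and $|P|\le3|\tau|^{-2}$.
So $F$ and $\psi$ are analytic in the strip, and
$$
i\psi=-\frac{\pi\nu}2+\tau+\int_\tau^{\pi\nu/2}\bigl(1-\sqrt{1-P}\bigr)\,ds .
$$
The last integral is uniformly bounded, and for fixed $\tau$ it converges to the integral in (\ref{Eq:cn}). Furthermore,
$$
\frac{dF}{dr}=-F\left(\frac{3\kappa z\tanh r}{1-\kappa z}+j\tanh r+i\mu y\right).
$$
Every term here contains a factor $y$, which decays exponentially as $|\Re r|\to\infty$. We can therefore move the contour to the line $\Re\tau=4$.

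On this line (\ref{Eq:inner}) shows that $|y|$, $|\tanh r|$ and $|e^{-i\gamma}|$ are comparable to $\nu/|\tau|$ when $|\tau|\le\nu$.
When $|\tau|\ge\nu$, the functions $\tanh r$ and $e^{\pm i\gamma}$ are bounded and $y=O(e^{-|\tau|/\nu})$. Thus
$$
|dF/d\tau|\le\const\cdot\nu^p|\tau|^{-p-1}e^{-|\tau|/(2\nu)} .
$$
For $p<0$ this gives $I_{j,\mu}=O(e^{-\pi\nu/2})$.

For $p>0$ we note that $\nu^{-p}F\to2^\mu\tau^{-p}(1-\alpha\tau^{-2})^{-3/2}$ together with the derivative, and we apply dominated convergence.
We integrate (\ref{Eq:cn}) term by term, using $\int_{4-i\infty}^{4+i\infty}e^\tau\tau^{-s}d\tau=2\pi i/\Gamma(s)$, and obtain
$$
I_{j,\mu}=2\pi\,2^\mu\nu^pe^{-\pi\nu/2}\bigl(b_p+o(1)\bigr).
$$
The first product in (\ref{Eq:DI}) gives the stated formula, and the second one is $O(\nu^{1-\beta}e^{-\pi\nu})$.
\end{proof}

\section{Fast rotation: the case $\nu^2\ge2$}\label{Se:fast}

In the previous section positivity came from two facts: the powers $\tau^{-s}$ with $s>0$ have positive inverse Laplace transforms, and they are closed under multiplication.
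For finite $\nu$ we need a class of functions of $\psi$ with similar properties. In this section a prime denotes $d/d\psi$.

\subsection{A cone of functions}

Let $\U$ be the set of functions of the form
\begin{equation}\label{Eq:U}
f(\psi)=a+\int_{-\infty}^\infty u(\xi)e^{i\xi\psi}d\xi ,
\end{equation}
where $a\ge0$, and $u\ge0$ is integrable, even and non-increasing on $(0,\infty)$.
Up to a factor, these are the characteristic functions of symmetric unimodal distributions. We use two classical facts \cite[Sections 3.6 and 4.5]{Lukacs}.
\begin{itemize}
\item The convex cone $\U$ is closed under multiplication (Wintner's theorem).
\item A continuous pointwise limit of functions from $\U$ belongs to $\U$.
\end{itemize}
In particular, let $f\in\U$, and let $N$ be a power series with non-negative coefficients which converges at $f(0)$. Then $N(f)\in\U$.

\begin{lemma}\label{Le:ode}
Let $N$ be a power series with non-negative coefficients and radius of convergence larger than $h_0>0$.
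Let $h:\mathbb R\to(0,h_0]$ satisfy
$$
(\log h)''=-N(h),\qquad h(0)=h_0,\qquad h'(0)=0 .
$$
Then $h\in\U$.
\end{lemma}

\begin{proof}
For $f\in\U$ put
$$
(\mathcal Tf)(\psi)=\exp\left(-\int_0^\psi(\psi-s)f(s)\,ds\right)
=e^{-a\psi^2/2}\exp\int_{-\infty}^\infty(\cos\xi\psi-1)\frac{u(\xi)}{\xi^2}\,d\xi .
$$
We claim that $\mathcal Tf\in\U$. This is a case of a theorem of Medgyessy \cite{Medgyessy}, and the proof is short.
Replace $u/\xi^2$ by $\min\{n,u/\xi^2\}$. The last factor becomes a positive multiple of the exponential of a function from $\U$, so it belongs to $\U$.
Now let $n\to\infty$, and note that the Gaussian factor is also in $\U$.

It follows that the Picard iterations $h^{(0)}=h_0$, $h^{(n+1)}=h_0\,\mathcal T\bigl(N(h^{(n)})\bigr)$ belong to $\U$ and take values in $(0,h_0]$.
The function $x\mapsto N(e^x)$ is Lipschitz on $(-\infty,\log h_0]$.
Hence $\log h^{(n)}\to\log h$ uniformly on bounded intervals, and $h\in\U$.
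\end{proof}

\begin{lemma}\label{Le:positive}
Let $f\in\U$ be non-constant and converge exponentially to its limit $a$ at infinity. Then
$$
\int_0^\infty f\cos\psi\,d\psi>0 .
$$
Suppose in addition that $w$ is odd, and that $w'\in\U$ is not identically zero and decays exponentially. Then
$$
\int_0^\infty fw\sin\psi\,d\psi\ge0,
$$
and the inequality is strict if $a>0$.
\end{lemma}

\begin{proof}
By Fourier inversion, the density $u$ in (\ref{Eq:U}) is real-analytic and the first integral equals $\pi u(1)$.
If $u(1)=0$, then $u$ vanishes on $[1,\infty)$ and hence everywhere, so $f$ is constant. Thus $u(1)>0$.

Let $v$ be the density of $w'$. Then $v(1)>0$ and $w=2\int_0^\infty v(\xi)\,\xi^{-1}\sin\xi\psi\,d\xi$.
We write $fw=aw+(f-a)w$. Integrating by parts in the first term and using Fubini's theorem in the second, we get
$$
\int_0^\infty fw\sin\psi\,d\psi=\pi a\,v(1)+\pi\int_0^\infty\frac{v(\xi)}\xi\bigl(u(1-\xi)-u(1+\xi)\bigr)d\xi .
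$$
The last integrand is non-negative because $|1-\xi|\le1+\xi$.
\end{proof}

\subsection{The separatrix belongs to the cone}

\begin{lemma}\label{Le:cone}
Let $\nu^2\ge2$ and $0\le\mu\le1$. Then $y$, $\rho$, $\gamma'$ and $\cos\mu\gamma$, regarded as functions of $\psi$, belong to $\U$.
\end{lemma}

\begin{proof}
Consider the function
$$
h=\frac y{y+2}\in(0,\tfrac13],\qquad\mbox{so that}\qquad y=\frac{2h}{1-h}.
$$
We have $(\log h)'=(1-h)(\log y)'$ and $(d\log y/dr)^2=1-z$. So (\ref{Eq:P}) and Lemma~\ref{Le:coef} give
\begin{equation}\label{Eq:h}
\nu^2\bigl((\log h)'\bigr)^2=(1-h)^2\Bigl(1-\sum_{n\ge1}e_ny^{2n}\Bigr)=1-Q(h),
\end{equation}
where
$$
Q(h)=2h+(4e_1-1)h^2+\sum_{n\ge2}\frac{4^ne_nh^{2n}}{(1-h)^{2n-2}} .
$$
The Taylor coefficients of $Q$ are non-negative, and its radius of convergence is larger than $\frac13$.
Differentiating (\ref{Eq:h}), we obtain
$$
(\log h)''=-\frac h{2\nu^2}\,\frac{dQ}{dh}.
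$$
By Lemma~\ref{Le:ode}, $h\in\U$. Hence $y\in\U$.
The functions $\rho$ and $\gamma'=\nu^{-1}y\,(1-P(y^2))^{-1/2}$ are power series in $y$ with non-negative coefficients, so they are in $\U$ too.

Next we integrate the elementary identity $\gamma/\sin\gamma=\int_0^\infty(\cosh s+\cos\gamma)^{-1}ds$ with respect to $y=\cos\gamma$. This gives
$$
\frac{\pi^2}4-\gamma^2=2\int_0^\infty\log(1+y\sech s)\,ds
=2\sum_{n\ge1}\frac{h^n}n\int_0^\infty\bigl(1-(1-2\sech s)^n\bigr)ds .
$$
The integrands on the right are non-negative, so $\pi^2/4-\gamma^2\in\U$. Finally, Euler's product for the cosine can be written as
$$
\cos\mu\gamma=\prod_{n=1,3,5,\dots}\left(1-\frac{\mu^2}{n^2}+\frac{4\mu^2}{\pi^2n^2}\Bigl(\frac{\pi^2}4-\gamma^2\Bigr)\right),
$$
and each factor belongs to $\U$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pr:signs} for $\nu^2\ge2$]
By (\ref{Eq:lip}), all functions in Lemma~\ref{Le:cone} converge exponentially as $\psi\to\infty$.
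The functions $\rho\,y^j\cos\mu_j\gamma$ are non-constant elements of $\U$, so $C_j>0$ by Lemma~\ref{Le:positive}.

If $\mu_j=0$, then $S_j=0$. Otherwise we apply the second part of that lemma to $f=\rho\,y^j$ and $w=\sin\mu_j\gamma$.
This is allowed because $w'=\mu_j\gamma'\cos\mu_j\gamma\in\U$.
We get $S_j\ge0$. For $j=0$ the inequality is strict, since $\mu_0>0$ and $\rho\to1$ at infinity.
\end{proof}

\section{Slow rotation: the case $\nu^2\le2$}\label{Se:slow}

In this case (\ref{Eq:lip}) gives $0<d\psi/dr\le\sqrt2$, and we need no other estimate of the phase.

\begin{lemma}\label{Le:slow}
Let $\nu^2\le2$. Let $\chi(r)$ be continuous, non-negative and non-increasing on $[0,\infty)$, with $\chi(0)>0$. Then the three integrals
\begin{equation}\label{Eq:three}
\int_0^\infty\chi\,\gamma y\sin\psi\,d\psi,\qquad
\int_0^\infty\chi\,\gamma y\sin\psi\,dr,\qquad
\int_0^\infty\chi\,y\cos\psi\,dr
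\end{equation}
are positive.
\end{lemma}

\begin{proof}
The function $\chi$ is a positive mixture of indicators of intervals $[0,R)$ with $0<R\le\infty$. So it suffices to consider such an indicator.

Let $r_*=\pi/\sqrt2$. The Fourier transform of $\sech r$ and an integration by parts give
\begin{equation}\label{Eq:sech}
\int_0^\infty\sech r\cos(\sqrt2r)\,dr=\frac\pi2\sech r_*,\qquad
\int_0^\infty\tanh r\sech r\sin(\sqrt2r)\,dr=\frac\pi{\sqrt2}\sech r_* .
\end{equation}
The function $\tanh r\sech r$ decreases for $r\ge r_*$, so the part of the second integral over $[r_*,\infty)$ is negative. Therefore
\begin{equation}\label{Eq:hump0}
\int_0^\pi\tanh\frac\psi{\sqrt2}\,\sech\frac\psi{\sqrt2}\,\sin\psi\,d\psi\ge\pi\sech r_* .
\end{equation}

Let $r_1$, $y_1$ and $\gamma_1$ be the values of $r$, $y$ and $\gamma$ at $\psi=\pi$.
On $[0,\pi]$ the function $r-\psi/\sqrt2$ is non-decreasing, and it takes values between $0$ and $d=r_1-r_*$.
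Since $\sech(x+d)/\sech x$ is non-increasing in $x$, we have on this interval
$$
\gamma\ge\tanh r\ge\tanh\frac\psi{\sqrt2},\qquad
y\ge\sech\Bigl(\frac\psi{\sqrt2}+d\Bigr)\ge\frac{y_1}{\sech r_*}\sech\frac\psi{\sqrt2}.
$$
Together with (\ref{Eq:hump0}) this gives
\begin{equation}\label{Eq:hump}
\int_0^\pi\gamma y\sin\psi\,d\psi\ge\pi y_1,\qquad
\int_0^{r_1}\gamma y\sin\psi\,dr\ge\frac{\pi y_1}{\sqrt2}.
\end{equation}

For $R\le r_1$ the first two integrals in (\ref{Eq:three}) are clearly positive. Let $R>r_1$.
We have $y_1\le\sech r_*<\frac12$, so $\gamma y=\gamma\cos\gamma$ decreases for $r\ge r_1$.
By the second mean value theorem, the part of the first integral over $r\in[r_1,R)$ is at least $-2\gamma_1y_1>-\pi y_1$.
The corresponding part of the second integral is at least
$$
-\int_{\gamma_1}^{\pi/2}\gamma\,d\gamma\ge-\frac\pi2\arcsin y_1\ge-\frac{\pi^2}6\,y_1>-\frac{\pi y_1}{\sqrt2}.
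$$
By (\ref{Eq:hump}), both integrals are positive.

For the third integral we use $\cos\psi\ge\cos\min\{\sqrt2r,\pi\}$.
This minorant changes sign once, from plus to minus, so it is enough to check that its integral against $\sech r$ over $[0,\infty)$ is positive.
By (\ref{Eq:sech}) and $e^{-r}\le\sech r\le2e^{-r}$, this integral equals
$$
\frac\pi2\sech r_*-\int_{r_*}^\infty\bigl(1+\cos\sqrt2r\bigr)\sech r\,dr\ \ge\ \Bigl(\frac\pi2-\frac43\Bigr)e^{-r_*}>0 .
$$
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pr:signs} for $\nu^2\le2$]
For $0\le\mu\le1$ the functions
$$
y,\qquad \frac1{1-\kappa y^2},\qquad \rho,\qquad \frac{\rho-1}y,\qquad \cos\mu\gamma,\qquad \frac{\sin\mu\gamma}\gamma
$$
are non-negative and non-increasing in $r\ge0$. For the first four this holds because they are power series in $y$ with non-negative coefficients.

We integrate by parts in (\ref{Eq:CS}), using $dy/dr=-y\sin\gamma$. Then $C_j$ becomes the second integral in (\ref{Eq:three}) with
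$$
\chi=\rho\left(\Bigl(\frac{3\kappa y^{j+1}}{1-\kappa y^2}+j\Bigr)\frac{\sin\gamma}\gamma\cos\mu_j\gamma+\mu_jy^j\,\frac{\sin\mu_j\gamma}\gamma\right).
$$
Hence $C_j>0$.
The number $S_1$ is the first integral in (\ref{Eq:three}) with $\chi=\rho\,\gamma^{-1}\sin\beta\gamma$, so $S_1\ge0$.
Finally, writing $\rho=(\rho-1)+1$ and integrating the second term by parts, we get
$$
S_0=\int_0^\infty\frac{\rho-1}y\,\frac{\sin\mu_0\gamma}\gamma\;\gamma y\sin\psi\,d\psi
+\mu_0\int_0^\infty\cos(\mu_0\gamma)\,y\cos\psi\,dr .
$$
Both terms are positive by Lemma~\ref{Le:slow}.
\end{proof}

\section{Derivation of the main results}

\begin{proof}[Proof of Theorem~\ref{Th:main}]
Equation (\ref{Eq:split}) is Lemma~\ref{Le:melnikov}. Suppose that $\Theta_+=\Theta_-=0$. Then (\ref{Eq:ThetaCS}) gives
$$
k_0C_0+k_1C_1=0,\qquad k_0S_0-k_1S_1=0 .
$$
The determinant of this system is $-\mathcal D$, which is not zero by Proposition~\ref{Pr:signs}.
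So $k_0=k_1=0$, and hence $g_1=g_2=0$, contrary to the assumption.

Choose a sign for which $\Theta_\pm\ne0$. The function $\Im(\Theta_\pm e^{i\vartheta})$ has two simple zeros on the circle.
The same is then true for $J^s_\pm-J^u_\pm$ for all small $\varepsilon>0$.
These zeros correspond to homoclinic orbits of $\Gamma_\varepsilon$ which are transversal inside the energy level.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Co:main}]
The argument is standard, compare \cite[Chapter III]{Moser}.
We may assume that $E_0>|g_1|+|g_2|$. Then each level with $E>E_0$ is a three-dimensional torus without equilibria.
By the Birkhoff--Smale theorem, a transversal homoclinic orbit produces a horseshoe.
So the entropy is positive, and there are infinitely many hyperbolic periodic orbits with transversal homoclinic orbits.

Let $F$ be a meromorphic integral on the level.
The points where neither $F$ nor $1/F$ is analytic form a closed invariant set, which is discrete in every local two-dimensional section.
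By compactness, this set is a finite union of periodic orbits.
Choose a periodic orbit of the horseshoe outside it. Replacing $F$ by $1/F$ if necessary, we may assume that $F$ is analytic near this orbit.
Then $F$ is constant on its unstable manifold.

Take a local section through the chosen orbit.
By the $\lambda$-lemma, infinitely many disjoint arcs of the unstable manifold converge in $C^1$ to the local unstable curve.
Therefore $F$ is constant on every short analytic arc transversal to this curve.
So $F$ is constant on an open set, and hence on the whole level.

A meromorphic integral on the phase space restricts to a meromorphic function on all but countably many levels.
It is constant on those with $E>E_0$. Thus $dF\wedge dE$ vanishes on an open set, and hence identically.
Conversely, in the two excluded cases a second integral is given by the energy of one link or by $J$.
\end{proof}

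\section{Comparison with a small parameter limit}

When the outer mass of the classical pendulum is small, the integrals become elementary.
In our normalisation $g_1=A_1g_2$ and $A_2=l_2/l_1$, while $A_1\to\infty$ as $m_2/m_1\to0$.
In this limit $\nu^2\to l_2/l_1$, the phase $\psi$ tends to $\nu r$, and
$$
\kappa\sim\frac4{A_1},\qquad 1-\beta\sim\frac{2\nu^2}{A_1},\qquad k_0\sim g_2A_1^{1/2},\qquad k_1=O(A_1^{-3/2}).
$$
Equation (\ref{Eq:ThetaCS}) then gives
$$
\Theta_\pm\sim2\pi g_2\,\nu^2A_1^{1/2}\left(\frac3{\sinh(\pi\nu/2)}\pm\frac1{\cosh(\pi\nu/2)}\right).
$$
Combined with analyticity, a computation of this type proves splitting outside a proper analytic subset of the parameter space, but it does not locate that subset.
Proposition~\ref{Pr:signs} shows that the subset is empty.
For example, it covers the textbook pendulum with equal masses and lengths ($\nu^2=1$) and the pendulum made of two identical uniform rods ($\nu^2=7/12$).

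The threshold $E_0$ depends on the parameters, and we have not estimated it.
In particular, we do not claim that the first term of (\ref{Eq:split}) dominates when $\varepsilon$ is fixed and $\nu\to\infty$.
Corollary~\ref{Co:main} excludes integrals on the whole phase space and on high energy levels. It makes no statement about an individual level of low energy.

\begin{thebibliography}{99}

\bibitem{BGLP} R.~Barrio, V.~Gelfreich, J.~T.~L\'azaro, J.~R.~Pacha, Singularly embedded solitons and Stokes phenomenon in the fifth order KdV equation, arXiv:2611.18102 (2026).

\bibitem{BN} S.~V.~Bolotin, P.~Negrini, A variational criterion for nonintegrability, Russian J. Math. Phys. 5 (1997), 415--436.

\bibitem{Burov} A.~A.~Burov, On the non-existence of a supplementary integral in the problem of a heavy two-link plane pendulum, J. Appl. Math. Mech. 50 (1986), 123--125.

\bibitem{Dullin} H.~R.~Dullin, Melnikov's method applied to the double pendulum, Z. Phys. B 93 (1994), 521--528.

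\bibitem{GL01} V.~Gelfreich, V.~Lazutkin, Splitting of separatrices: perturbation theory and exponential smallness, Russian Math. Surveys 56 (2001), 499--558.

\bibitem{GL} V.~Gelfreich, L.~Lerman, Separatrix splitting at a Hamiltonian $0^2i\omega$ bifurcation, arXiv:1409.3042 (2014).

\bibitem{GS} V.~Gelfreich, D.~Sauzin, Borel summation and splitting of separatrices for the H\'enon map, Ann. Inst. Fourier 51 (2001), 513--567.

\bibitem{Ivanov} A.~V.~Ivanov, Study of the double mathematical pendulum, I, III, IV: Regul. Chaotic Dyn. 4 (1999), 5 (2000), 6 (2001); II: J. Phys. A 34 (2001).

\bibitem{KBKB} K.~Kaheman, J.~J.~Bramburger, J.~N.~Kutz, S.~L.~Brunton, Saddle transport and chaos in the double pendulum, Nonlinear Dyn. 111 (2023), 7199--7233.

\bibitem{Lukacs} E.~Lukacs, Characteristic Functions, 2nd ed., Griffin, London, 1970.

\bibitem{Medgyessy} P.~Medgyessy, On a new class of unimodal infinitely divisible distribution functions and related topics, Studia Sci. Math. Hungar. 2 (1967), 441--446.

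\bibitem{Melnikov} V.~K.~Melnikov, On the stability of the center for time-periodic perturbations, Trans. Moscow Math. Soc. 12 (1963), 1--57.

\bibitem{MN} V.~Moauro, P.~Negrini, Chaotic trajectories of a double mathematical pendulum, J. Appl. Math. Mech. 62 (1998), 827--830.

\bibitem{Moser} J.~Moser, Stable and Random Motions in Dynamical Systems, Princeton University Press, 1973.

\bibitem{SGWY} T.~Shinbrot, C.~Grebogi, J.~Wisdom, J.~A.~Yorke, Chaos in a double pendulum, Amer. J. Phys. 60 (1992), 491--499.

\bibitem{SS} T.~Stachowiak, W.~Szumi\'nski, Non-integrability of restricted double pendula, Phys. Lett. A 379 (2015), 3017--3024.

\bibitem{Suris} Yu.~B.~Suris, On the complex separatrices of some standard-like maps, Nonlinearity 7 (1994), 1225--1236.

\bibitem{SM} W.~Szumi\'nski, A.~J.~Maciejewski, Dynamics and non-integrability of the double spring pendulum, J. Sound Vib. 589 (2024), 118550.

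\end{thebibliography}

\end{document}
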